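\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.55cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\dist}{dist}
\def\DEF#1{\textbf{\emph{#1}}}

\title{Shortest Paths in Undirected Graphs with Negative Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected undirected graph with $n$ vertices, $m$ edges, real edge weights, and no negative cycle. We show that the distances from a source can be computed in $\tO(m(h+1))$ expected time if every vertex is reached by a shortest path with at most $h$ negative edges. This is the undirected counterpart of the Bellman--Ford bound. For this, we maintain the blossoms of a matching problem while the weights decrease continuously.

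We also show that $\tO(m\gamma^{-1}\log W)$ expected time suffices, regardless of $h$, if the weight of each cycle is at least $\gamma$ times the sum of its absolute weights. Here $W$ bounds the ratio of the nonzero absolute weights. This gives a near-linear time approximation scheme for all undirected graphs without negative cycles, with error proportional to the absolute weight of the path. Finally, we find a minimum mean cycle of an undirected graph in $\tO(mn)$ expected time, matching Karp's bound for directed graphs up to logarithmic factors.
\end{abstract}

\section{Introduction}

Let $G$ be a connected simple undirected graph with $n$ vertices, $m$ edges, and weights $w\colon E(G)\to\mathbb R$. The weights are \DEF{conservative} if no cycle has negative weight. For a fixed source $s$, we write $\dist(v)$ for the minimum weight of a simple path from $s$ to $v$. The \DEF{length} of an edge set $J$ is $\ell(J)=\sum_{e\in J}|w(e)|$. We use $W\ge 2$ for an upper bound on the ratio of any two nonzero edge lengths, and $\tO(\cdot)$ hides powers of $\log n$.

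We consider the problem of computing $\dist(v)$ for all $v$. It looks like its directed relative, but the usual methods fail. Replacing a negative edge by two opposite arcs creates a negative cycle. Moreover, a prefix of a shortest path need not be shortest: in a triangle $suv$ with $w(su)=w(sv)=1$ and $w(uv)=-1$, each of $u$ and $v$ is best reached through the other.

The problem is traditionally solved with weighted nonbipartite matching~\cite{EJ73,Gab83}, and the structure of its solutions was described by Seb\H{o}~\cite{Seb90}. The best bounds that we know of are $O(n(m+n\log n))$ for real weights, and $\tO(m\sqrt n\log W)$ or $\tO(Wn^\omega)$ for integers in $[-W,W]$, where $\omega$ is the matrix multiplication exponent. See Gabow and Sankowski~\cite{GS13} and the scaling algorithms in~\cite{GT91,DPS18}. In contrast, Bernstein, Nanongkai, and Wulff-Nilsen~\cite{BNW22} solve the directed problem with integer weights in near-linear time. The recent almost-linear algorithm for general matching~\cite{OAI26} is for the unweighted problem.

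\paragraph*{Paths with few negative edges.}
Let $h(v)$ be the smallest number of negative edges on a shortest path from $s$ to $v$, and let $h=\max_v h(v)$. In a directed graph, alternating the algorithms of Bellman--Ford and Dijkstra takes $\tO(m(h+1))$ time~\cite{DI17}. A refinement that charges each vertex for its own $h(v)$ is a basic tool in~\cite{BNW22}. In an undirected graph, matching algorithms can profit from a small \emph{total} number of negative edges, but we are not aware of a bound in terms of $h$.

We obtain the refined bound $\tO\bigl(\sum_v \deg(v)(h(v)+1)\bigr)$ for undirected graphs with real weights. As in the parametric shortest path algorithms of Karp and Orlin~\cite{KO81} and Young, Tarjan, and Orlin~\cite{YTO91}, we lower some weights at a common speed and charge each change of an optimal solution to an increase in its slope. The difficulty is that the nesting of the blossoms also changes, even when no optimal solution does. We represent the blossoms by a tree that ignores these changes. Our main structural lemma says that, when some solutions do change, the other vertices keep their ancestor relations in this tree. The next change can then be found by orthogonal range searching.

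\paragraph*{Near-linear time for cycles with slack.}
We say that $w$ has \DEF{slack} $\gamma\in(0,1]$ if $w(C)\ge\gamma\,\ell(C)$ for every cycle $C$. This does not limit $h$. For instance, a chain of copies of the triangle above has slack $1/3$ and $h=\Theta(n)$. We compute exact distances in $\tO(m\gamma^{-1}\log W)$ expected time, by inserting the edges along a hierarchy of low-diameter decompositions as in~\cite{BNW22}.

Adding $\varepsilon|w(e)|$ to each edge gives any conservative weights slack $\varepsilon/2$. Thus, in \emph{every} conservative graph, we can approximate all distances from $s$ in $\tO(m\varepsilon^{-1}\log W)$ expected time. The error at $v$ is at most $\varepsilon$ times the length of a shortest path to $v$. For nonnegative weights, this is the usual notion of $(1+\varepsilon)$-approximation. We do not obtain an \emph{exact} near-linear algorithm for all conservative weights.

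\paragraph*{Minimum mean cycles.}
Karp~\cite{Karp78} finds a cycle of minimum mean weight in a directed graph in $O(mn)$ time. For undirected graphs, the best strongly polynomial bound that we found in the literature is $O(n^2\min\{n^2,m\log n\})$; see Babenko and Karzanov~\cite{BK09}. Our method gives $\tO(mn)$. Table~\ref{tab} lists the results.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
problem & expected time & reference\\ \hline\hline
exact distances, conservative weights & $\tO(m(h+1))$ & Theorem~\ref{thm:hops}\\ \hline
exact distances, slack $\gamma$ & $\tO(m\gamma^{-1}\log W)$ & Theorem~\ref{thm:slack}\\ \hline
approximate distances, conservative weights & $\tO(m\varepsilon^{-1}\log W)$ & Corollary~\ref{cor:approx}\\ \hline
minimum mean cycle & $\tO(mn)$ & Theorem~\ref{thm:mean}\\ \hline
\end{tabular}
\caption{Results for undirected graphs with real weights.}
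\label{tab}
\end{table}

\paragraph*{Organization.}
Section~\ref{sec:basics} describes optimality certificates for matchings. Section~\ref{sec:sweep} shows how to maintain such a certificate while weights decrease. The applications are in Section~\ref{sec:paths}.

\section{Basics of joins and blossoms}
\label{sec:basics}

\paragraph*{Computational model.}
In constant time, we can add, subtract, and compare weights, and multiply or divide them by $O(\log n)$-bit integers. Our algorithms always return correct answers. Randomness affects only their running times.

\paragraph*{Joins.}
For $u\ne v$, a \DEF{$u$--$v$ join} is an edge set whose vertices of odd degree are exactly $u$ and $v$. A $u$--$u$ join is an \DEF{even} edge set, one with all degrees even. A $u$--$v$ join decomposes into a $u$--$v$ path and cycles. Hence, for conservative weights, it contains a $u$--$v$ path of no larger weight.

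\paragraph*{Assemblies.}
Let $H$ be a connected graph with $N$ vertices. A \DEF{$v$-matching} is a matching that covers every vertex except $v$. A \DEF{ring} is a cyclic sequence $a_1b_1,\dots,a_kb_k$ of an odd number of distinct oriented edges. Its \DEF{gaps} are the pairs $(b_i,a_{i+1})$, with indices modulo $k$. We allow $k=1$ and $b_i=a_{i+1}$.

Consider a sequence of rings $D_1,\dots,D_q$ that partitions $E(H)$, and let $H_j$ be the spanning subgraph with edge set $D_1\cup\dots\cup D_j$. The sequence is an \DEF{assembly} if
\begin{itemize}
\item[(A1)] the two vertices of each gap of $D_j$ are connected in $H_{j-1}$; and
\item[(A2)] $\sum_j(|D_j|-1)=N-1$.
\end{itemize}
By (A1), adding $D_j$ merges at most $|D_j|$ components into one. Since $H$ is connected, (A2) forces it to merge exactly $|D_j|$ components, one per gap. These components are the \DEF{cells} of $D_j$, and $D_j$ joins them in an odd cycle. The components of the graphs $H_j$, viewed as vertex sets, are the \DEF{blossoms}. They all have odd size.

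For a blossom $Y$ and $v\in Y$, we define a matching $M^Y_v$ that covers $Y\setminus\{v\}$. It is empty if $Y=\{v\}$. Otherwise, $Y$ is formed by a ring $D$ with $|D|\ge3$. We take the $(|D|-1)/2$ edges of $D$ that pair up the cells not containing $v$. Each cell now has one vertex that is covered or equals $v$, and we recurse in the cell with this vertex. We write $M_v$ for $M_v^{V(H)}$. It contains exactly $(|D|-1)/2$ edges of every ring $D$.

\paragraph*{Certificates.}
Let $c$ be edge weights for $H$. Given $\pi\colon V(H)\to\mathbb R$, the \DEF{level} of an edge is
\[
\zeta(uv)=\pi(u)+\pi(v)+c(uv).
\]
We call $\pi$ a \DEF{labeling} for $c$ if the edges of each ring $D$ have a common level $\zeta(D)$. An assembly with a labeling is a \DEF{certificate} for $c$ if $\zeta(D_1)\le\dots\le\zeta(D_q)$.

This is a form of Edmonds' duality~\cite{Edm65}. The description of blossoms by such levels appears in Cygan, Gabow, and Sankowski~\cite{CGS15}; see also~\cite{Seb90}. We prove the facts that we need.

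\begin{lemma}\label{lem:cert}
Fix an assembly and weights $c$.
\begin{itemize}
\item[(i)] A labeling exists and can be computed in $\tO(|E(H)|)$ time.
\item[(ii)] For every labeling, $\pi(v)-c(M_v)$ does not depend on $v$.
\item[(iii)] In a certificate, each $M_v$ is a $v$-matching of minimum weight.
\item[(iv)] Assemblies with the same rings in different orders have the same matchings $M_v$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), we start with $\pi=0$ and process the rings in order. Suppose that the $i$th edge of a ring has level $\zeta_i$ and joins the cells $C_{i-1}$ and $C_i$. We add $d_i$ to all labels in $C_i$, where $d_{i+1}-d_{i-1}=\zeta_i-\zeta_{i+1}$. The ring is odd and the right sides sum to zero, so these equations have a solution that vanishes on a largest cell. The ring now has a common level, and earlier rings still do. Each vertex is relabeled $O(\log N)$ times.

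Every $v$-matching $M'$ satisfies
\[
\sum_{e\in M'}\zeta(e)=c(M')-\pi(v)+\sum_u\pi(u).
\]
For $M'=M_v$, the left side is $\sum_D\zeta(D)(|D|-1)/2$. This gives (ii).

The graph $H_j$ has $N-\sum_{i\le j}(|D_i|-1)$ components, all odd. Thus, a matching has at most $\sum_{i\le j}(|D_i|-1)/2$ edges in $H_j$, and $M_v$ attains this bound for every $j$. If the levels are nondecreasing, $M_v$ therefore minimizes the left side above. This gives (iii).

The definition of a labeling does not involve the order of the rings. Applying (ii) to all $c$ shows that neither do the differences $\mathbf 1_{M_v}-\mathbf 1_{M_u}$ of incidence vectors. An edge is in $M_v$ exactly if it has coefficient $1$ in this difference for some $u$. This gives (iv).
\end{proof}

\section{Maintaining a certificate under decreasing weights}
\label{sec:sweep}

We fix a root $r\in V(H)$ and write $M=M_r$. For $v\neq r$, let $v'$ be its partner in $M$. Each blossom $Y$ has a unique \DEF{base}, the vertex $\beta$ that $M$ does not match within $Y$. Inside $Y$, the matching $M$ equals $M^Y_\beta$. In particular, at most one edge of $M$ leaves $Y$.

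\subsection{The tree of an assembly}

Let $v\ne r$, and let $D$ be the ring that contains $vv'$. Traverse $D$ in the direction that passes this edge from $v$ to $v'$. If the next edge is passed from $x$ to $u$, we make $u$ the \DEF{parent} of $v$. We say that the \DEF{tree edge} from $v$ to $u$ belongs to $D$. It need not be an edge of $H$. The parents depend only on the rings, not on their order.

\begin{lemma}\label{lem:tree}
In each component of $H_j$, the tree edges that belong to $D_1,\dots,D_j$ form a spanning tree directed towards the base.
\end{lemma}

\begin{proof}
We use induction on $j$. Let $C_0,\dots,C_{k-1}$ be the cells of $D_j$ in cyclic order, with the base of their union in $C_0$. The edges of $M\cap D_j$ join the bases of $C_{2i-1}$ and $C_{2i}$. Hence, the new tree edges start at the bases of $C_1,\dots,C_{k-1}$ and link the cells in two chains
\begin{equation}\label{eq:chains}
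C_1\to C_3\to\dots\to C_{k-2}\to C_0,
\qquad
C_{k-1}\to C_{k-3}\to\dots\to C_2\to C_0 .
\end{equation}
Together with the trees of the cells, they form the required tree.
\end{proof}

Thus, the parents define a spanning tree rooted at $r$. An edge $f=ab$ of $H$ \DEF{covers} the tree edges on the tree path from $a$ to $b$. By Lemma~\ref{lem:tree}, they belong to the ring of $f$ or to earlier rings.

Suppose that a ring $B$ immediately precedes a ring $A$. We say that $B$ \DEF{splits} a gap of $A$ if the rings before $B$ do not connect its two vertices. Such a gap lies in the blossom formed by $B$, so there is at most one.

\begin{lemma}\label{lem:swap}
The ring $B$ splits a gap of $A$ if and only if some edge of $A$ covers a tree edge of $B$. If no gap is split, exchanging $A$ and $B$ gives an assembly.
\end{lemma}

\begin{proof}
Delete the tree edges of $B$ from the tree, and call the resulting forest $\Phi$. By Lemma~\ref{lem:tree}, a gap of $A$ is split exactly if its vertices are not connected in $\Phi$.

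Suppose that no gap is split. The tree edges of $A$ join gap vertices and connect all cells of $A$. So all endpoints of edges of $A$ lie in one component of $\Phi$, and no tree edge of $B$ is covered. Also, (A1) and (A2) survive the exchange.

Conversely, suppose that no tree edge of $B$ is covered. Then $\Phi$ connects the endpoints of each edge of $A$, and the vertices of all gaps with at most one exception. Going around $A$ shows that it connects the vertices of the last gap too.
\end{proof}

\subsection{Pivots}

Now suppose that $B$ immediately precedes $A$ and splits its gap $(x,y)$. Then $x$ and $y$ lie in different cells of $B$. These two cells divide $B$ into an arc $B_0$ with an even number $2j\geq 2$ of edges and an arc $B_1$ with an odd number of edges. Let $Q_0,Q_1,\dots,Q_{2j}$ be the cells along $B_0$, with $x\in Q_0$ and $y\in Q_{2j}$.

A \DEF{pivot} replaces $B,A$ by two rings $A^*,B^*$, in this order. We get $A^*$ by inserting $B_0$ into the gap $(x,y)$ of $A$, and $B^*$ is $B_1$, closed by a new gap. Each gap of $A^*$ is connected by earlier rings, and $A^*$ connects $Q_0$ with $Q_{2j}$. So (A1) holds, as does (A2), and we have a new assembly.

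Let $Y$ be the blossom containing $A$ and $B$ just after both have been added. If we contract the components formed by the earlier rings, then $A$, $B_0$, and $B_1$ become three internally disjoint paths from $Q_0$ to $Q_{2j}$ that span $Y$. The blossoms $Y=Y_0\subset Y_1\subset\dots\subset V(H)$ containing $Y$ are the same before and after the pivot.

We define a set $X$ of \DEF{affected} vertices along this chain. First,
\[
X\cap Y_0=Q_1\cup Q_3\cup\dots\cup Q_{2j-1}.
\]
Next, suppose that the ring forming $Y_{i+1}$ has cells $Y_i,C_1,\dots,C_{k-1}$ in cyclic order. Let $a\in Y_i$ be the endpoint of its edge to $C_1$, and let $b\in Y_i$ be the endpoint of its edge to $C_{k-1}$. We add $C_1,C_3,\dots$ to $X$ if $b\in X$, and we add $C_2,C_4,\dots$ if $a\in X$. Every edge of this ring then has $\mathbf 1_X(a)+\mathbf 1_X(b)$ endpoints in $X$.

\begin{lemma}\label{lem:pivot}
Let $\pi$ be a labeling of the old assembly for arbitrary weights $c$, and set $\delta=\zeta(A)-\zeta(B)$. Then $\pi+\delta\mathbf 1_X$ is a labeling of the new assembly. The new matchings $M^*_v$ satisfy $M^*_v=M_v$ for $v\notin X$, and $c(M^*_v)=c(M_v)+\delta$ for $v\in X$.
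\end{lemma}

\begin{proof}
Each edge of $B_0$ has one endpoint in $X$, and the edges of $A\cup B_1$ have none. So $A^*$ and $B^*$ have common levels. The rings that form $Y_1,Y_2,\dots$ were treated above. Any other ring is a single edge or lies in a cell that is contained in $X$ or disjoint from $X$. Thus, we have a labeling.

Both $M_x$ and $M^*_x$ pair $Q_{2i-1}$ with $Q_{2i}$ for $i=1,\dots,j$. Both pair the interior cells of $A$ among themselves, and likewise those of $B_1$. All other choices are made in unchanged rings, so $M^*_x=M_x$. Since $x\notin X$, Lemma~\ref{lem:cert}(ii) gives $c(M_v^*)-c(M_v)=\delta\mathbf 1_X(v)$. This holds for all $c$, so $M^*_v=M_v$ for $v\notin X$.
\end{proof}

Taking $c=\mathbf 1_A$ and $\pi=0$ shows that $M_v^*\neq M_v$ for $v\in X$. The next lemma is the reason why a pivot can be charged to $X$.

\begin{lemma}\label{lem:stable}
Suppose that $r\notin X$. Every vertex outside $X\cup\{r\}$ has the same nearest proper ancestor outside $X$ before and after the pivot. In each of the two trees, at most one vertex outside $X$ has its parent in $X$.
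\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pivot}, $M$ does not change. Let $\beta$ be the base of some $Y_i$. The matching $M_\beta$ agrees with $M$ inside $Y_i$, and its other edges are chosen in unchanged rings. So $M_\beta$ does not change, and $\beta\notin X$.

Let $v\notin X\cup\{r\}$. First suppose that $vv'\notin A\cup B$. Then the parent $u$ of $v$ does not change. Let $zu$ be the edge following $vv'$ in their ring. These two edges have equally many endpoints in $X$. If $u\in X$, it follows that $v'\in X$ and $z\notin X$. Since $v'$ and $z$ lie in one cell, this cell must be some $Y_i$. But its base is $v'$, a contradiction. So $u\notin X$.

If $vv'\in B_0$, then $v'$ lies in a cell $Q_i$ with $i$ odd. The next edge is in $B_0$ and leads out of $X$. If $vv'\in A\cup B_1$ and $v'\notin Q_0\cup Q_{2j}$, the next edge is in $A\cup B_1$. In both cases, the parent is again unchanged and outside $X$.

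It remains to consider $vv'\in A\cup B_1$ with $v'\in Q_0\cup Q_{2j}$, say $v'\in Q_0$. The base of $Y$ is not in $X$, so each of $Q_1,Q_3,\dots$ is left by an edge of $M\cap B_0$. Since only one edge of $M$ leaves a cell, $M$ pairs $Q_{2i-1}$ with $Q_{2i}$ for all $i$. In particular, the edge of $M$ leaving $Q_{2j}$ is in $B_0$, so only one vertex $v$ falls into this case.

Let $Z\in\{A,B_1\}$ contain $vv'$, and let $u$ be the far endpoint of the edge of $Z$ at $Q_{2j}$. In one of the two assemblies, $Z$ is a ring, and the parent of $v$ is $u$. In the other, $Z\cup B_0$ is a ring, and the tree path from $v$ passes through $Q_1,Q_3,\dots,Q_{2j-1}$ and then reaches $u$. In both trees, $u$ is the nearest proper ancestor of $v$ outside $X$.
\end{proof}

\subsection{The algorithm}

From now on, all vertices other than $r$ have degree $O(1)$. We are given a certificate for $c$, an edge set $F$, and a number $T>0$. We set $g=\mathbf 1_F$ and $c_t=c-tg$, and we want a certificate for $c_T$. We assume that $M$ is still a minimum $r$-matching for $c_T$.

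We sweep $t$ from $0$ to $T$ and keep the labels $\pi_t(v)=c_t(M_v)-c_t(M)$. While the rings are fixed, the level of each ring is a line in $t$. Its \DEF{speed}, the negative of its slope, is an integer. It equals the level of the ring for the weights $g$.

\paragraph*{Removing ties.}
Lemmas~\ref{lem:cert}--\ref{lem:stable} remain valid if weights and times are pairs of numbers, added componentwise and compared lexicographically. For $e\in D_j$, we replace $c(e)$ by
\[
\bigl(c(e),\ 5NUj+\xi(e)\bigr),
\]
where the $\xi(e)$ are independent and uniform in $\{1,\dots,U\}$, and $U$ is a sufficiently large polynomial in $N$. We recompute the labels. By Lemma~\ref{lem:cert}(ii), $\xi$ contributes at most $(N+1)U$ in absolute value to any level. So the levels are strictly increasing at the starting time $(0,0)$. The following argument is a variant of the isolation lemma~\cite{MVV87}.

\begin{lemma}\label{lem:generic}
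With probability at least $1-N^{-4}$, every certificate for every $c_t$ has the following properties: different rings have different lines, and different pairs of these lines never cross at the same time.
\end{lemma}

\begin{proof}
For an edge $e=uv$ and an integer $j$, minimize $c(e)+c(M')+c(M'')$ over all $u$-matchings $M'$ and $v$-matchings $M''$ with $g(e)+g(M')+g(M'')=j$. Let $z(e,j)$ be the second coordinate of the minimum. In a certificate, $(M_u,M_v)$ attains the minimum for its own value of $j$, by Lemma~\ref{lem:cert}(iii). Up to a term common to all edges, the line of $e$ is this minimum minus $jt$.

Write $z_i=z(e_i,j_i)$. Equal lines imply $z_1-z_2=0$, and simultaneous crossings imply
\[
(j_3-j_4)(z_1-z_2)-(j_1-j_2)(z_3-z_4)=0 .
\]
In either case, an expression $\Psi=\sum_i\alpha_iz_i$ vanishes, where the $\alpha_i$ are nonzero and sum to zero. Moreover, some ring $D$ contains $e_i$ for exactly one index $i$. There are $N^{O(1)}$ possible expressions.

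Fix $\Psi$, an edge $f$, and all values of $\xi$ except $\xi(f)$. As a function of a real variable $\xi(f)$, each $z_i$ is a minimum of lines with slopes in $\{0,1,2\}$. So at most $8$ values are breakpoints of some $z_i$, and at most $9$ other values are zeros of $\Psi$ with nonzero slope. By a union bound, with the stated probability $\xi(f)$ avoids these values for all $\Psi$ and $f$.

In this event, $\Psi=0$ implies that all partial derivatives of $\Psi$ vanish. For $e_i=uv$, the derivative of $z_i$ with respect to $\xi(f)$ is $[f=e_i]+[f\in M_u]+[f\in M_v]$. Its sum over $f\in D$ is $[e_i\in D]+|D|-1$. Hence $\sum_i\alpha_i[e_i\in D]=0$, contrary to the choice of $D$.
\end{proof}

\paragraph*{Events.}
Assume the conclusion of Lemma~\ref{lem:generic}. We order the rings by their current levels, without storing this order. As time passes, it changes by single exchanges of adjacent rings. By Lemma~\ref{lem:swap}, we keep a certificate, with the same tree, until an edge of a faster ring $A$ covers a tree edge of a slower ring $B$ and their levels meet. We call this moment an \DEF{event}.

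At an event, we pivot. The two levels are equal, so by Lemma~\ref{lem:pivot} the current labels still give a certificate. The ring $A^*$ inherits the speed of $A$, and $B^*$ that of $B$. Thus, their new order is correct just after the event.

Applying Lemma~\ref{lem:pivot} to $g$ shows that $g(M_v)$ increases for each $v\in X$, by the difference of the two speeds. The weight of $M_v$ at the time of the event is unchanged. If the first coordinate of this time is less than $T$, then $r\notin X$, since otherwise $M_r^*$ would be lighter than $M$ at time $T$.

\begin{lemma}\label{lem:time}
After $\tO(N)$ preprocessing time, each event with $r\notin X$ can be found and processed in $\tO(|X|)$ amortized time.
\end{lemma}

\begin{proof}
We store the label of each vertex as a line. Each ring is kept in a balanced tree that supports splitting, joining, reversal, and access by position. Its sequence starts at the unique gap between two edges outside $M$, which lies in the cell $C_0$ of~\eqref{eq:chains}.

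The tree of the assembly is stored as a sequence of nested parentheses, one pair per vertex. We give the parentheses increasing integer tags in a polynomial range. Such tags can be maintained under insertions and deletions with $O(\log N)$ amortized time and tag changes per operation~\cite{DS87,BCDFZ02}. The two tags of $r$ stay fixed. Each vertex $v$ thus has an interval $I_v$, and ancestor queries take constant time.

\emph{Finding the event.} Represent an edge $ab$ of $H$ by the point whose coordinates are the opening tags of $a$ and $b$. It covers the tree edge from $v$ to its parent exactly if one coordinate lies in $I_v$ and the other does not. This condition describes at most four rectangles. We decompose them into $O(\log^2N)$ products of dyadic intervals, which we call boxes. Each point lies in $O(\log^2N)$ boxes.

For each box in use, we keep the lower envelope of the lines of its points, and the upper envelope of the lines of its tree edges. The line of the tree edge from $v$ is that of $vv'$. Envelopes can be maintained in search trees with $O(\log^2N)$ time per insertion or deletion~\cite{OvL81}. The first envelope minus the second is concave and currently nonnegative. Binary search finds when it becomes negative, together with a pair of lines responsible for this. A priority queue over the boxes yields the next event, an edge of $A$, and a vertex $v$ whose tree edge belongs to $B$.

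\emph{Changing the rings.} Given a ring and a vertex $z$ in one of its cells, we can locate this cell in polylogarithmic time. In each chain of~\eqref{eq:chains}, excluding $C_0$, we use binary search to find the first cell whose base is $z$ or an ancestor of $z$. If neither chain has one, then $z\in C_0$. Locating $v$ in $A$ gives the split gap $(x,y)$. Locating $x$ and $y$ in $B$ gives the two arcs. The pivot then takes $O(1)$ sequence operations. The new starting gaps are among the old ones and the three newly created gaps.

\emph{Listing $X$.} A cell of a ring $D$ can be listed by a graph search along edges of level less than $\zeta(D)$. We list $Q_1,Q_3,\dots$ in this way. Whenever we list a vertex, we put its incident rings that have at least three edges and come after the ring being processed into a priority queue, ordered by level and without repetitions. Here $A$ and $B$ count as processed together.

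When we extract a ring $D$, all vertices listed so far lie in its cell containing $Y$. So we know the gap in this cell, and we can list the cells that $D$ adds to $X$. There are at least $(|D|-1)/2$ of them, which pays for traversing $D$. Rings that never enter the queue add nothing to $X$. The total time is $\tO(|X|)$.

\emph{Changing the tree.} We delete the parentheses of $X$. By Lemma~\ref{lem:stable}, the remaining ones are correctly nested for the new tree. At most one vertex $v\notin X$ has a new parent in $X$, and we find it by inspecting the end edges of $A$ and $B_1$. Its ancestors in $X$ form a path directly above it. We wrap their parentheses around those of $v$. The other vertices of $X$ have no descendants outside $X$, so we insert them as leaves, parents first.

Only the labels in $X$ get new lines. Since degrees other than that of $r$ are bounded, the new lines and tags affect $\tO(|X|)$ points and rectangles, amortized. We delete and reinsert these, and update their boxes.
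\end{proof}

\paragraph*{Finishing.}
We stop when there is no further event with first coordinate less than $T$. We advance to the earlier of $(T,0)$ and the next event, and sort the rings by level, putting the slower ring first in case of a tie. Dropping the second coordinates gives a certificate for the original $c_T$.

In the original weights, the final $M_v$ is optimal both at time $T$ and at some time $t_0<T$, namely that of the last pivot or $0$. If $M'$ is any optimal $v$-matching at time $T$, subtracting the two comparisons gives $g(M_v)\le g(M')$. So $v$ was affected at most $g(M')$ times.

In particular, the sweep takes $\tO(N^2)$ time if the conclusion of Lemma~\ref{lem:generic} holds. We abort any run that takes longer, check the final certificate in $\tO(N)$ time, and restart on failure. We have proved the following.

\begin{theorem}\label{thm:sweep}
Let $H$ have $N$ vertices, all of bounded degree except possibly $r$. Suppose we are given a certificate for $c$, an edge set $F$, and $T>0$ such that $M_r$ is a minimum $r$-matching for $c'=c-T\mathbf 1_F$. Let $k_v$ be the smallest number of edges of $F$ in a minimum $v$-matching for $c'$. We can compute a certificate for $c'$, with the same $M_r$, in $\tO(N+\sum_vk_v)$ expected time.
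\end{theorem}

\section{Shortest paths and mean cycles}
\label{sec:paths}

\subsection{From paths to matchings}

We replace each vertex $v$ of $G$ by a path on $\deg(v)$ vertices with edges of weight zero, and we attach one original edge to each of them. The resulting graph $G'$ has size $O(m)$ and maximum degree at most three. Joins of $G'$ project to joins of $G$, and paths of $G$ lift to paths of $G'$, with the same nonzero edges. So conservativeness, slack, distances, and the values $h(v)$ are preserved. Any copy of $s$ serves as the source.

We build $H$ by a variant of the standard reduction to matching. For each vertex $v$ of $G'$, there is a pair $K_v$ of vertices joined by an edge of weight zero. For each edge $e=uv$ of $G'$, there is an edge $x_ey_e$ of weight zero. All these edges form the matching $M$. The edge $e$ also gets eight \DEF{ports}:
\begin{itemize}
\item \emph{direct} ports of weight $w(e)$, joining $x_e$ to $K_u$ and $y_e$ to $K_v$;
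\item \emph{crossed} ports of weight $|w(e)|$, joining $x_e$ to $K_v$ and $y_e$ to $K_u$.
\end{itemize}
Finally, a root $r$ is joined to all other vertices by edges of weight zero.

Consider a $z$-matching $M'$. An edge $e$ of $G'$ is \DEF{special} if $x_e$ or $y_e$ equals $z$ or is matched to $r$. A vertex in some $K_v$ is a \DEF{stub} if it equals $z$, is matched to $r$, or is matched by a port of a special edge. There are at most two special edges, each with at most one port in $M'$, and at most two stubs. Let $J(M')$ consist of the nonspecial edges $e$ for which $x_e$ and $y_e$ are matched into different pairs.

\begin{lemma}\label{lem:join}
The odd-degree vertices of $J(M')$ are those $v$ for which $K_v$ has exactly one stub. The ports of nonspecial edges in $M'$ have total weight at least $2w(J(M'))$. Conversely, let $P$ be a path of nonspecial edges between the odd-degree vertices, or the empty path if there are none. Then these ports can be replaced by two direct ports for each edge of $P$, keeping the stubs and completing the $z$-matching with edges of $M$.
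\end{lemma}

\begin{proof}
A nonspecial edge $e\notin J(M')$ uses no port, or it uses two ports into one pair, of total weight $w(e)+|w(e)|\ge0$. An edge $e\in J(M')$ uses one port into each of its two pairs, of total weight at least $2w(e)$. Since each $K_v$ has even size, the first two claims follow. For the converse, the stubs and the ports along $P$ occupy either both vertices of a pair or neither.
\end{proof}

Let $L=\ell(E(G))$ and $\Lambda=4L+1$. To \DEF{raise} an edge of $G'$, we add $\Lambda$ to the weights of its ports. If $w$ is conservative, Lemma~\ref{lem:join} shows that $M$ is a minimum $r$-matching, whichever edges are raised and whatever the weights at $r$ are. So the hypothesis of Theorem~\ref{thm:sweep} will always hold.

If all negative edges are raised, a certificate is immediate. We take $\pi=0$. The rings are the triangles $rzz'$ for $zz'\in M$, followed by all other edges as rings of size one, sorted by weight.

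To \DEF{select the source}, we lower the two edges from $r$ to $K_s$ by $\Lambda$. A matching contains at most one of them, so this takes $\tO(m)$ expected time by Theorem~\ref{thm:sweep}. Once the source is selected and no edge is raised, each optimal $z$-matching with $z\ne r$ matches $r$ into $K_s$. By Lemma~\ref{lem:join},
\[
c(M_z)=2\dist(v)-\Lambda\qquad\text{for } z\in K_v .
\]
The labels then give all distances. On request, we get a shortest path to $v$ from $J(M_z)$ in $\tO(m)$ time.

\subsection{Paths with few negative edges}

\begin{theorem}\label{thm:hops}
In an undirected graph with conservative real weights, all distances from $s$ can be computed in $\tO\bigl(\sum_v\deg(v)(h(v)+1)\bigr)=\tO(m(h+1))$ expected time.
\end{theorem}

\begin{proof}
We raise the negative edges and select the source. Then we lower the set $F$ of raised ports by $\Lambda$, using Theorem~\ref{thm:sweep}. It remains to bound $k_z$. For $z\in K_v$, a shortest path with $h(v)$ negative edges gives $k_z\le2h(v)$.

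Now let $z=x_e$ with $e=uv$. The case $z=y_e$ is symmetric. In an optimal $z$-matching, $y_e$ is matched into $K_u$ or $K_v$. Write $d$ for the distance from $s$ in $G'-e$. By Lemma~\ref{lem:join}, the optimal weight is
\[
\min\{\,|w(e)|+2d(u),\ w(e)+2d(v)\,\}-\Lambda .
\]
A simple path to an endpoint of $e$ can use $e$ only as its last edge. Hence, the minimum equals $|w(e)|+2\dist(u)$ if $w(e)<0$, and $w(e)+2\min\{\dist(u),\dist(v)\}$ otherwise. In both cases, we get an optimal matching from any shortest path in $G'$ to the appropriate endpoint, after deleting $e$ if it is present. So $k_z\le2\max\{h(u),h(v)\}+1$. Summing over $z$ gives the bound.
\end{proof}

The crossed ports are needed here. Without them, $k_z$ would depend on shortest paths in $G'-e$, which may have many more negative edges.

\subsection{Cycles with slack}

We use the random partition of Calinescu, Karloff, and Rabani~\cite{CKR04}, as implemented by Mendel and Schwob~\cite{MS09}. Edges of length zero are contracted beforehand.

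\begin{lemma}[\cite{CKR04,MS09}]\label{lem:ldd}
Given a connected undirected graph with $O(m)$ edges, nonnegative lengths $\ell$, and $\Delta>0$, we can sample an edge set $Z$ in $\tO(m)$ expected time with the following properties. Vertices that remain connected after deleting $Z$ have $\ell$-distance at most $\Delta$ in the original graph, and $\Pr[e\in Z]=O(\ell(e)\log m/\Delta)$ for every edge $e$.
\end{lemma}

\begin{lemma}\label{lem:short}
Suppose that $w$ has slack $\gamma$. Let $J$ be a $u$--$v$ join with $w(J)\le\Delta$, where $u$ and $v$ have $\ell$-distance at most $\Delta$. Then $\ell(J)\le3\Delta/\gamma$.
\end{lemma}

\begin{proof}
Take a $u$--$v$ path $P$ with $\ell(P)\le\Delta$. The symmetric difference $J\triangle P$ decomposes into cycles. Therefore,
\[
\gamma(\ell(J)-\Delta)\le\gamma\,\ell(J\triangle P)\le w(J\triangle P)\le w(J)+\ell(P)\le2\Delta.\qedhere
\]
\end{proof}

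\begin{theorem}\label{thm:slack}
In an undirected graph whose real weights have slack $\gamma$, all distances from $s$ can be computed exactly in $\tO(m\gamma^{-1}\log W)$ expected time. The algorithm does not need to know $\gamma$.
\end{theorem}

\begin{proof}
We scale the weights so that the nonzero lengths lie in $[1,W]$, and we choose the least $I\geq 0$ with $2^{I+1}\ge L$. Independently for $i=0,\dots,I$, we apply Lemma~\ref{lem:ldd} to $G'$ with parameter $2^i$. Let $Z_i$ be the sampled set together with all edges of length at least $2^i$. We still have $\Pr[e\in Z_i]=O(\ell(e)\log m/2^i)$. Set $R_i=Z_i\cup\dots\cup Z_I$ and $R_{I+1}=\emptyset$.

We begin with $R_0$ raised. This set contains all negative edges, so we have a certificate. In phase $i=0,\dots,I$, we lower the ports of $R_i\setminus R_{i+1}\subseteq Z_i$, using Theorem~\ref{thm:sweep}. We select the source only after the last phase.

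Fix a phase $i$ and a vertex $z\neq r$, and let $\Delta=2^{i+1}$. At the end of the phase, exactly $R_{i+1}$ is raised. For these weights, choose an optimal $z$-matching $M'$ with as few ports as possible, breaking ties by a fixed rule. It depends only on $R_{i+1}$, so it is independent of $Z_i$. Write $J=J(M')$. Every port of a nonspecial edge in $M'$ belongs to an edge of $J$, since two ports of one edge into the same pair could be replaced by two edges of $M$.

Replacing $zz'$ by $rz'$ in $M$ gives a $z$-matching of weight zero. So $M'$ has nonpositive weight and contains no raised port. Edges outside $R_{i+1}$ have length at most $\Delta$. Thus, the ports of special edges contribute at least $-2\Delta$, and Lemma~\ref{lem:join} gives $w(J)\le\Delta$.

If $J$ has odd-degree vertices, they lie in one component of $G'-R_{i+1}$, so their $\ell$-distance is at most $\Delta$. Lemma~\ref{lem:short} now yields $\ell(J)\le3\Delta/\gamma$. By independence,
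\[
\mathbb E[k_z]\le2+2\,\mathbb E\,|J\cap Z_i|=O(\gamma^{-1}\log m).
\]
Hence, each of the $O(\log(mW))$ phases takes $\tO(m/\gamma)$ expected time.
\end{proof}

Let $w$ be conservative, let $0<\varepsilon\le1/2$, and set $w'=w+\varepsilon|w|$. Then $|w|/2\le|w'|\le2|w|$, and $w'(C)\ge\varepsilon\ell(C)$ for each cycle $C$. So $w'$ has slack $\varepsilon/2$. Computing its distances gives the following.

\begin{corollary}\label{cor:approx}
In an undirected graph with conservative real weights, we can compute in $\tO(m\varepsilon^{-1}\log W)$ expected time values $d(v)$ such that
\[
\dist(v)\le d(v)\le w(P)+\varepsilon\,\ell(P)
\]
for every vertex $v$ and every $s$--$v$ path $P$. On request, an $s$--$v$ path of weight at most $d(v)$ is returned in $\tO(m)$ time.
\end{corollary}

\subsection{Minimum mean cycles}

As in the directed case~\cite{KO81,YTO91}, we lower all weights until a cycle of weight zero appears.

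\begin{theorem}\label{thm:mean}
In an undirected graph with real weights and at least one cycle, a cycle of minimum mean weight can be found in $\tO(mn)$ expected time.
\end{theorem}

\begin{proof}
After adding a constant, the weights of $G$ are nonnegative. Let $\mu$ be the minimum mean. We build $G'$ and $H$, omitting the crossed ports. Lemma~\ref{lem:join} and the initial certificate remain valid. Let $F$ consist of the ports of the original edges, and let $w_t$ be the weights of $G'$ after subtracting $t$ from these edges. Then $M$ is optimal exactly while $w_t$ is conservative, that is, for $t\le\mu$.

We run the sweep without a final time. We stop at the first pivot that changes $M_r$, or that gives some $M_z$ more than $2n+4$ edges of $F$. The earlier pivots take $\tO(mn)$ time by Lemma~\ref{lem:time}, and the last one takes $\tO(m)$ time. Let $t$ be the first coordinate of its time. Since $M$ is optimal at that moment, $t\le\mu$. Let $M'$ be the new matching that made us stop, and let $J=J(M')$.

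We claim that $G'$ has a cycle $C$ of nonspecial edges whose original edges all lie in $J$. If $M_r$ changed, then $J$ is nonempty and even, so it contains such a cycle. Otherwise, $J$ has at least $n+2$ original edges. Deleting the special edges and contracting the remaining nonoriginal edges leaves at most $n+2$ vertices. So these edges of $J$ contain a cycle of the contracted graph, and this cycle lifts to $C$.

The set $J\triangle C$ is a join with the same odd-degree vertices as $J$ and with weight $w_t(J)-w_t(C)$. It contains a path of no larger weight between these vertices. By Lemma~\ref{lem:join} and the optimality of $M'$, we get $w_t(C)\le0$. The original edges of $C$ therefore form a nonempty even set in $G$ with mean at most $t\le\mu$. Every cycle in a decomposition of this set has mean $\mu$.

As before, we abort runs that exceed the time bound. We check the cycle and the certificate at time $t$, and restart on failure.
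\end{proof}

\section{Conclusion}

We have shown that blossoms can be maintained under decreasing weights at a polylogarithmic cost per change of an optimal matching. This carries the Bellman--Ford bound and Karp's bound over to undirected graphs, and it gives near-linear time when the cycles have slack.

Exact distances in near-linear time for all conservative integer weights remain open. In directed graphs, vertex potentials absorb the solution of one scale before the next is solved. Here the blossoms would have to be absorbed too, and we do not know a low-diameter decomposition that accounts for them. It would also be interesting to remove the randomization from Theorem~\ref{thm:sweep}, where it serves only to break ties.

\end{document}
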